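\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\theoremstyle{plain} \swapnumbers
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{subsec}[thm]{}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{notation}[thm]{Notation}
\theoremstyle{remark}
\newtheorem{remark}[thm]{Remark}
\makeatletter\let\c@equation\c@thm\makeatother
\renewcommand{\theequation}{\thethm}
\newenvironment{mysubsection}[1]
{\begin{subsec}\begin{upshape}\textbf{#1.}}
{\end{upshape}\end{subsec}}
\newcommand{\supsect}[2]{\begin{center}\textbf{#1.\quad #2}\end{center}}

\newcommand{\F}{\mathbb{F}_2}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Ext}{\operatorname{Ext}}
\newcommand{\Sq}{\operatorname{Sq}}
\newcommand{\Tot}{\operatorname{Tot}}
\newcommand{\holim}{\operatorname{holim}}
\newcommand{\Ind}{\operatorname{Ind}}
\newcommand{\Qb}{\overline{Q}}
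\newcommand{\Ic}{\mathcal{I}}
\newcommand{\Pc}{\mathcal{P}}
\newcommand{\Oc}{\mathcal{O}}
\newcommand{\Bb}{\mathbb{B}}
\newcommand{\Rb}{\mathbb{R}}
\newcommand{\MUG}{MU^{((G))}}
\newcommand{\lra}[1]{\langle #1\rangle}

\begin{document}

\title[The New Doomsday Conjecture on the $3$-line]
{Toda brackets of Kervaire classes and the New Doomsday Conjecture on the $3$-line}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove Minami's New Doomsday Conjecture on the $3$-line of the mod $2$ Adams spectral sequence: if $n$ is divisible by a sufficiently high power of $2$, no nonzero class in $\Ext_A^{3,n}(\F,\F)$ is a permanent cycle. The families which remained open are those of $h_a^2h_{b+1}+h_{a+1}h_b^2$, corresponding to the Toda brackets $\lra{\theta_a,2,\theta_b}$. We detect these classes using formal modules of height at most two over a cyclotomic ring, and then apply the Gap Theorem of Hill, Hopkins and Ravenel.
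\end{abstract}

\maketitle

\section*{Introduction}
Toda brackets were introduced as a way of building new elements in the homotopy groups of spheres out of old ones (see \cite{Toda}), and J.~Cohen showed in \cite{Cohen} that brackets of all orders generate the stable stems from the classes of Hopf invariant one. Higher brackets are also the obstructions to rectifying chain complexes in a homotopy category (see \cite{Kh}), and the Adams differentials are among them (see \cite{CF}). The hard problem is to decide whether such obstructions vanish along an infinite family.

\begin{mysubsection}{Brackets of Kervaire classes}
Let $\theta_j$ denote an element detected by $h_j^2$. If $\theta_a$ and $\theta_b$ exist and have order $2$, the bracket $\lra{\theta_a,2,\theta_b}$ is defined. Since $d_2(h_{j+1})=h_0h_j^2$, the class which corresponds to it in Moss's theorem \cite{Moss} is
\begin{equation}\label{eqz}
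z_{a,b}:=h_a^2h_{b+1}+h_{a+1}h_b^2\ \in\ \Ext_A^{3,\,2^{a+1}+2^{b+1}}(\F,\F).
\end{equation}
It is nonzero for $b\geq a+2$, and $\Sq^0z_{a,b}=z_{a+1,b+1}$.

A class of this kind can survive even though the entries of the bracket do not exist. There is no $\theta_b$ for $b\geq 7$, by \cite{HHR}. Nevertheless $h_1h_{b+1}$, which corresponds to $\lra{\eta,2,\theta_b}$, is a permanent cycle for all large $b$, and so is $z_{1,b}$ (see \cite{Mah,Bru}).
\end{mysubsection}

\begin{mysubsection}{The New Doomsday Conjecture}
Minami conjectured that for each $s$ there is an integer $n(s)$ such that no class in the image of $(\Sq^0)^{n(s)}$ on the $s$-line survives to a nonzero element of $E_\infty$ (see \cite{Min1,Min2}). In particular, each $\Sq^0$-family should have only finitely many survivors.

For $s=1$ this follows from Adams's solution of the Hopf invariant one problem \cite{Ad}. For $s=2$ the essential case is the Kervaire invariant one problem, solved by Hill, Hopkins and Ravenel \cite{HHR} (see \cite{LWX} for the last dimension). For $s=3$, Burklund and Xu proved that $d_4(h_j^3)\neq 0$ for $j\geq 6$. They point out in \cite[\S 1]{BX} that this leaves open precisely the families $\{z_{j,j+k}\}_{j\geq0}$, one for each $k\geq 2$.

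Our main result is that there is an integer $a_0$ such that $z_{a,b}$ is not a permanent cycle whenever $a\geq a_0$ and $b\geq a+2$ (Theorem \ref{tbracket}). We deduce the conjecture for $s=3$, with one bound for all families (Theorem \ref{tmain}).
\end{mysubsection}

\begin{mysubsection}{The approach}
We follow the strategy of Ravenel \cite{RavA} and of \cite{HHR}: map the Adams--Novikov $E_2$-term to the cohomology of a cyclic group acting on a formal module, and show that the corresponding homotopy group vanishes. The equivariant input is taken from \cite{HHR}, in a localization of higher height like those of \cite{BHSZ}. Two further ingredients are needed on the $3$-line.

First, the cohomology of the cyclic group vanishes in the degree in question. We therefore use a diagram consisting of a formal module together with all of its isomorphisms. The bracket is then detected by a pole of an explicit rational function, much as the $\beta$-elements are in \cite{MRW}.

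Second, we must control every lift of $z_{a,b}$ to the Adams--Novikov $E_2$-term. On the $2$-line one has a list of generators, but the $3$-line has not been computed. We replace the list by a descent along the Frobenius map, an idea familiar from the generic cohomology of \cite{CPSK}. Stability of $\Ext_A$ under $\Sq^0$ is discussed in \cite{Hung,Pal}, and calculations of this type near $h_j^3$ appear in \cite{BX}. What matters here is a range of stability which is linear in the algebraic Novikov filtration.
\end{mysubsection}

\begin{notation}\label{nota}
Everything is localized at $2$, and $A$ is the Steenrod algebra. For $BP$ and $MU$ the \emph{weight} is half the internal degree, so $v_i$ and $t_i$ have weight $2^i-1$. We use the invariant ideals $I:=(2,v_1,v_2,\dots)$ and $I_e:=(2,v_1,\dots,v_{e-1})$ of $BP_*$. The cobar complex of $BP_*$ is denoted by $\Omega$, and its part of weight $N$ by $\Omega_N$. For a comodule $M$ we set
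$$H^{s,N}(M):=\Ext^{s,2N}_{BP_*BP}(BP_*,M).$$

A comodule killed by $I$ is a comodule over $P:=BP_*BP/I=\F[t_1,t_2,\dots]$. Graded by weight, $P$ is isomorphic to the dual Steenrod algebra. We identify $H^{s,N}(\F)$ with $\Ext_A^{s,N}:=\Ext_A^{s,N}(\F,\F)$, so that $h_i=[t_1^{2^i}]$. The Thom map $H^{s,N}(BP_*)\to\Ext_A^{s,2N}$ is then reduction mod $I$ followed by $\Sq^0$.

We need two known calculations.
\begin{enumerate}
\item[(a)] By \cite{Wang}, a basis of $\Ext_A^{3,*}$ is given by $h_0^3$, the classes $c_i\in\Ext_A^{3,11\cdot2^i}$, and
$$h_i^2h_j\ \ (j\geq i+2),\qquad h_ih_j^2\ \ (j\geq i+3),\qquad h_ih_jh_l\ \ (j\geq i+2,\ l\geq j+2).$$
We have $h_ih_{i+1}=0$, $h_ih_{i+2}^2=0$ and $h_{i+1}^3=h_i^2h_{i+2}$. In particular $\Sq^0$ is injective on the $3$-line, and $\Ext_A^{3,2^j}=0$.
\item[(b)] By \cite{Lin}, the classes $f_i$, the classes $h_i^2h_j^2$ ($j\geq i+4$), and the classes
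$$h_{i-1}^2h_jh_l+h_ih_{j-1}^2h_l+h_ih_jh_{l-1}^2\qquad(i\geq1,\ j\geq i+2,\ l\geq j+2)$$
are nonzero in $\Ext_A^{4,*}$.
\end{enumerate}
\end{notation}

\begin{mysubsection}{Organization}
In Section \ref{sdesc} we prove a product formula for the cohomology of $I^r/I^{r+1}$ in highly divisible weights. In Section \ref{sline} we use it to describe the Adams--Novikov $3$-line in weight $2^a+2^b$, modulo a power of $I_e$. In Section \ref{sdet} we show that a certain diagram of formal modules detects every lift of $z_{a,b}$. In Section \ref{stop} we compare this with a diagram of spectra, and obtain Theorems \ref{tbracket} and \ref{tmain}.
\end{mysubsection}

\section{Descent along the Frobenius map}\label{sdesc}
In this section we compare cohomology in weights $N$ and $2N$, for a class of $P$-comodules which is preserved by the comparison. We then iterate.

\supsect{\ref{sdesc}.A}{One step of the descent}

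\begin{defn}
Let $Q=\F[q_0,q_1,\dots]$ be the associated graded ring of the $I$-adic filtration of $BP_*$, and let $Q^r=I^r/I^{r+1}$ be its part of polynomial degree $r$. The generator $q_n$ has weight $2^n-1$, and the coaction is $q_n\mapsto\sum_i q_i\otimes t_{n-i}^{2^i}$. Set $\Qb:=Q/(q_0)$.

For a $P$-comodule $X$, we write $\Sigma^dX$ for $X$ with weights raised by $d$. We write $\Phi X$ for $X$ with weights doubled and with the coaction followed by the squaring map of $P$. Sending $q_{n+1}$ to $q_n$ gives
\begin{equation}\label{eqshift}
\Qb^{\,r}\ \cong\ \Sigma^r\Phi Q^r.
\end{equation}
\end{defn}

\begin{defn}
Let $P'\subset P$ be the Hopf subalgebra of squares, with quotient the exterior algebra $E=\Lambda(t_1,t_2,\dots)$. For a $P$-comodule $X$, the part of even weight of the $P'$-comodule $\Ext_E^b(X):=\Ext_E^b(\F,X)$ is $\Phi D^bX$ for a $P$-comodule $D^bX$. In weight $2N$ the Cartan--Eilenberg spectral sequence reads
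\begin{equation}\label{eqce}
H^{i,N}(D^bX)\ \Longrightarrow\ H^{i+b,2N}(X).
\end{equation}
It is a spectral sequence of modules over the cohomology of $P'$. For $X=\F$ its edge map is $\Sq^0$.
\end{defn}

\begin{lemma}\label{lkoszul}
We have $\Ext_E^0(Q^r)\cong\Phi Q^{\lfloor r/2\rfloor}$. For $b\geq1$ there is an exact sequence of $P'$-comodules
$$0\to\Ext_E^b(Q^r)\to Y_b\to Y_{b+1}\to\dots\to Y_{b+r}\to0,$$
where $Y_c:=\Sigma^{r+b}\Phi(Q^{r+b-c}\otimes Q^c)$.
\end{lemma}

\begin{proof}
The algebra $\Ext_E^*(\F)$ is polynomial on the classes $w_n=[t_n]$, $n\geq1$, and $w_n\mapsto q_n$ identifies it with $\Qb$ as a $P'$-comodule algebra (see, e.g., \cite[\S 2.1]{BX}). The $E$-coaction on $Q$ sends $q_n$ to $q_n\otimes1+q_0\otimes t_n$ for $n\geq1$. Hence $\Ext_E^*(Q)$ is the cohomology of $Q\otimes\F[w_1,w_2,\dots]$ under the differential $q_0\partial$, where
$$\partial:=\sum_{n\geq1}w_n\,\frac{\partial}{\partial q_n}.$$

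The complex $(\Qb\otimes\F[w_1,w_2,\dots],\partial)$ is the tensor product of the complexes $\F[q_n,w_n]$. So its cohomology is the ring of squares in $\Qb$, concentrated in degree $0$. Writing $Q=\bigoplus_jq_0^j\,\Qb$, we find that $\Ext_E^0(Q)=\F[q_0,q_1^2,q_2^2,\dots]$, which gives the first claim. We also find that for $b\geq1$, reduction mod $q_0$ maps $\Ext_E^b(Q^r)$ isomorphically onto the kernel of $\partial$ on $\Ext_E^b(\Qb^{\,r})=\Qb^{\,r}\otimes\Qb^{\,b}$.

The map $\partial$ is natural in the vector space $\Qb^{\,1}$, so it is a map of comodules. The remaining terms of the $\partial$-complex give the required sequence, by \eqref{eqshift}.
\end{proof}

\begin{defn}
For $N>0$, a $P$-comodule $X$ is \emph{$(s,N)$-good} if the product map
$$\mu_X:\bigoplus_{i+j=\sigma}H^{i,N}(\F)\otimes H^{j,0}(X)\ \to\ H^{\sigma,N}(X)$$
is bijective for $\sigma<s$ and injective for $\sigma=s$.

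Since $H^{0,N}(\F)=0$, this always holds if $s\leq0$. If $X$ is concentrated in positive weights the source of $\mu_X$ is zero, and the condition says that $H^{\sigma,N}(X)=0$ for $\sigma<s$.
\end{defn}

\begin{defn}\label{dchild}
A \emph{standard} comodule is one of the form $X=\Sigma^dQ^{r_0}\otimes Q^{r_1}\otimes\dots\otimes Q^{r_m}$, with $d\in\Z$. Factors $Q^0=\F$ may be inserted or deleted freely. Suppose that one factor, say $Q^{r_0}$, has been marked. For each choice of $0\leq i_j\leq r_j$ ($1\leq j\leq m$), put $i:=i_1+\dots+i_m$ and $Z:=Q^{i_1}\otimes\dots\otimes Q^{i_m}$. The \emph{children} of $X$ are the standard comodules
\begin{align*}
&\Sigma^{(d+i)/2}\,Q^{\lfloor r_0/2\rfloor}\otimes Z&&\text{of \emph{cost} }0,\\
&\Sigma^{(d+i+r'+c)/2}\,Q^{r'}\otimes Z\otimes Q^c&&\text{of \emph{cost} }c\qquad(c\geq1,\ 0\leq r'\leq r_0),
\end{align*}
whenever the exponent of $\Sigma$ is an integer.
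\end{defn}

\begin{lemma}\label{lstep}
Let $X$ be as in Definition \ref{dchild}, and assume that each of its children of cost $c$ is $(s-c,N)$-good. Assume also that either $d>0$, or $\Sq^0:H^{\sigma,N}(\F)\to H^{\sigma,2N}(\F)$ is bijective for $\sigma\leq s$. Then $X$ is $(s,2N)$-good.
\end{lemma}

\begin{proof}
The map $\mu_X$ is induced by a map of cobar complexes which is an exact functor of $X$, and $X$ is $(s,N)$-good exactly when the cone of this map has no cohomology below degree $s$. Thus good comodules are closed under extensions. Moreover, if $0\to X\to X^0\to X^1\to\cdots$ is a finite exact sequence in which each $X^j$ is $(s-j,N)$-good, then $X$ is $(s,N)$-good.

Filter the unmarked factors of $X$ by powers of $q_0$. By \eqref{eqshift} the quotients have the form $Y=\Sigma^{d+i}Q^{r_0}\otimes\Phi Z$, so it suffices to treat these. Since $E$ coacts trivially on $\Phi Z$, Lemma \ref{lkoszul} shows that $D^0Y$ is zero or a child of cost $0$. It also shows that for $b\geq1$, $D^bY$ is zero or has a resolution whose $j$-th term is a child of cost $b+j$. Hence $D^bY$ is $(s-b,N)$-good for every $b$.

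Now tensor the spectral sequence \eqref{eqce} for $Y$ in weight $0$ with $H^{*,N}(\F)$, and map it by multiplication to the spectral sequence in weight $2N$. On $E_2$-terms this map is $\bigoplus_b\mu_{D^bY}$, so it is bijective in total degree less than $s$ and injective in total degree $s$. This property passes from each page to the next, and so to the abutment. There the map is $\mu_Y\circ(\Sq^0\otimes1)$. Under either of our two assumptions $\Sq^0\otimes1$ is bijective in degrees at most $s$, so $Y$ is $(s,2N)$-good.
\end{proof}

\supsect{\ref{sdesc}.B}{A product formula}

\begin{defn}
Fix $s\geq1$. The \emph{descent tree} of $\Sigma^dQ^r$ is obtained by passing to children repeatedly. A branch stops when its total cost is at least $s$, or when it reaches the comodule $\F$. Each node has a \emph{principal} factor, the one descended from $Q^r$. We mark the principal factor if its exponent is positive. Otherwise we mark a factor of largest exponent.
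\end{defn}

\begin{lemma}\label{ldepth}
There is an integer $C_1$, depending only on $s$, such that the descent tree of $\Sigma^dQ^r$ has depth at most $\rho+C_1$ whenever $|d|,r<2^\rho$.
\end{lemma}

\begin{proof}
Consider a node of total cost less than $s$. Let $d'$ be its shift, $r'$ its principal exponent, and $\nu$ the sum of its other exponents. A step of cost $c$ increases $\nu$ by at most $c$, so $\nu<s$. Suppose that $k$ steps of cost $0$ lead to this node, and put $\rho':=\max(\rho-k,0)$. We claim that
$$r'<2^{\rho'}\qquad\text{and}\qquad|d'|\leq2^{\rho'}+s.$$
Indeed, a step of cost $0$ halves $r'$ (rounding down), and replaces $|d'|$ by at most $(|d'|+s)/2$. Any other step leading to such a node does not increase $r'$, and replaces $|d'|$ by at most $(|d'|+r'+s)/2$. So the claim follows by induction.

It follows that at depth $\rho+s$, any node at which the tree continues has $r'=0$, $|d'|\leq s+1$ and $\nu<s$. There are finitely many such nodes, up to deleting trivial factors. From then on, each step either raises the total cost, or has cost $0$ and lowers $\nu$, or has cost $0$ with $\nu=0$ and halves the nonzero integer $d'$. So no branch is infinite. Each node has only finitely many children at which the tree continues, so the remaining depth is bounded in terms of $s$.
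\end{proof}

\begin{prop}\label{pproduct}
For each $s$ there is an integer $C=C(s)\geq1$ with the following property. If $0\leq d,r<2^\rho$, and $N>0$ is divisible by $2^{\rho+C}$, then the product map
$$\bigoplus_{i+j=\sigma}H^{i,N}(\F)\otimes H^{j,d}(Q^r)\ \to\ H^{\sigma,N+d}(Q^r)$$
is bijective for $\sigma<s$.
\end{prop}

\begin{proof}
First consider the tree of $\Sigma^dQ^r$ with $d>0$. All of its nodes have positive shift, so its leaves have total cost at least $s$. Applying Lemma \ref{lstep} from the leaves to the root, we see that $H^{\sigma,N}(\Sigma^dQ^r)=0$ for $\sigma<s$, provided $2^{\rho+C_1}$ divides $N$.

For $b\geq1$ the comodule $D^b\F$ is zero or $\Sigma^{b/2}Q^b$. So by \eqref{eqce} and the previous paragraph there is an integer $C_2$, depending only on $s$, such that $\Sq^0:H^{\sigma,N}(\F)\to H^{\sigma,2N}(\F)$ is bijective for $\sigma\leq s$ whenever $2^{C_2}$ divides $N$.

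Finally, set $C:=C_1+C_2+1$ and consider the tree of $\Sigma^{-d}Q^r$. The comodule $\F$ is always good, and the second assumption of Lemma \ref{lstep} holds at every level of the tree. Hence $\Sigma^{-d}Q^r$ is $(s,N)$-good, as required.
\end{proof}

\section{The Adams--Novikov $3$-line}\label{sline}
In this section we construct a lift of the bracket class to $H^{3,*}(BP_*)$. We then show that it is the only class in its weight, up to an error which vanishes to high order along $I_e$. From now on $C:=C(6)$.

\begin{defn}\label{dx}
For $a\geq1$ let $T_a:=[t_1^{2^a}]\in\Omega^1$. Since $t_1$ is primitive, $dT_a=2B_a$ for a cocycle $B_a\in\Omega^2$ which reduces mod $I$ to $[t_1^{2^{a-1}}|t_1^{2^{a-1}}]$. Let $L_a\subset\Omega_{2^a}$ be the subcomplex spanned over $\Z_{(2)}$ by $T_a$ and $B_a$. For $b\geq a+2$ we put $N:=2^a+2^b$ and
$$x_{a,b}:=\tfrac12\,d(T_aT_b)=B_aT_b-T_aB_b\ \in\ \Omega_N^3.$$
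We use the same symbol for its class in $H^{3,N}(BP_*)$. This is the Bockstein of $T_aT_b\in H^{2,N}(BP_*/2)$, so it is killed by $2$. Its reduction mod $I$ is $z_{a-1,b-1}$, and its image under the Thom map is $z_{a,b}$.
\end{defn}

\begin{lemma}\label{lcount}
If $e\geq2C+3$, $R\geq2c+2$ and $W\leq2^{2C+1}R$, then $I^{R-1}\Omega\cap\Omega_W\subset I_e^c\Omega$.
\end{lemma}

\begin{proof}
The left side is spanned by monomials with at least $R-1$ factors from among $2,v_1,v_2,\dots$. At most $W/(2^e-1)\leq R/2$ of these factors can be $v_i$ with $i\geq e$.
\end{proof}

\begin{prop}\label{pline}
Let $e\geq2C+3$ and $c\geq1$. Assume that $2^{a-C}\geq2c+2$ and $b\geq a+2$. If $x\in H^{3,N}(BP_*)$ reduces mod $I$ to $z_{a-1,b-1}$, then $x$ and $x_{a,b}$ have the same image in $H^{3,N}(BP_*/I_e^c)$.
\end{prop}

\begin{proof}
It suffices to show that $x$ and $u\,x_{a,b}$ have the same image for some $u\in\Z_{(2)}$, since reducing mod $I$ then shows that $u$ is odd. We filter $\Omega$ by powers of $I$, so that the $r$-th quotient is the cobar complex of $Q^r$. Put $R:=2^{a-C}$. Note that $H^{*,0}(Q^r)$ is spanned by $q_0^r$.

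\smallskip
\emph{Case 1: $b\leq a+C$.} By Proposition \ref{pproduct} with $d=0$, multiplication by $q_0^r$ is a bijection $H^{\sigma,N}(\F)\to H^{\sigma,N}(Q^r)$ for $r<R$ and $\sigma\leq4$. We show by induction on $r\leq R-1$ that $x$ is represented by $u\,x_{a,b}+y$, for some $u$ and some cocycle $y\in I^r\Omega$.

Assume this for some $r<R-1$. The class of $y$ in $H^{3,N}(Q^r)$ is $q_0^rw$, where by \S \ref{nota}(a) $w$ is a linear combination of $h_{a-1}^2h_b$ and $h_ah_{b-1}^2$. If $b\leq a+3$ the second of these vanishes, so $w$ is $0$ or $z_{a-1,b-1}$.

The same is true if $b\geq a+4$. Indeed, since $d(B_aT_b)=d(T_aB_b)=2B_aB_b$, the connecting map $H^{3,N}(Q^r)\to H^{4,N}(Q^{r+1})$ sends $q_0^r$ times either monomial to $q_0^{r+1}h_{a-1}^2h_{b-1}^2$. This is nonzero by \S \ref{nota}(b), whereas the connecting map kills the class of $y$.

In both cases we can move $y$ into $I^{r+1}\Omega$ by subtracting a coboundary and a multiple of $2^rx_{a,b}$. This completes the induction. Since $N\leq2^{2C+1}R$, Lemma \ref{lcount} shows that the final $y$ lies in $I_e^c\Omega$.

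\smallskip
\emph{Case 2: $b>a+C$.} Put $R':=2^{b-C}$, so that $2^a<R'$. We write $\Omega_W/I^r$ for the part of weight $W$ of $\Omega/I^r\Omega$. Consider the maps of finitely filtered complexes
\begin{equation}\label{eqtwomaps}
L_a/2^R\ \to\ \Omega_{2^a}/I^R\qquad\text{and}\qquad(\Omega_{2^a}/I^{R'})\otimes L_b\ \to\ \Omega_N/I^{R'},
\end{equation}
given by inclusion and by multiplication. For $j=a,b$ the complex $L_j/2$ has zero differential, and its basis maps to the basis $h_j$, $h_{j-1}^2$ of $H^{\leq3,2^j}(\F)$. So by Proposition \ref{pproduct}, on the cohomology of each filtration quotient both maps are bijective in degrees at most $3$ and injective in degree $4$. Hence the cones of both maps have no cohomology in degrees at most $3$. For the first map this remains true after tensoring with $L_b$.

Using the second map, we see that $x$ is represented mod $I^{R'}$ by the image of a cocycle $\xi$ of $(\Omega_{2^a}/I^{R'})\otimes L_b$. Using the first, we may change $\xi$ by a coboundary so that it agrees mod $I^R$ with a cocycle
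$$u\,B_a\otimes T_b+u'\,T_a\otimes B_b$$
of $(L_a/2^R)\otimes L_b$. The cocycle condition says that $u+u'$ is divisible by $2^{R-1}$. Thus $x$ is represented by the sum of $u\,x_{a,b}$, an element of $(I^{R-1}\Omega\cap\Omega_{2^a})\cdot L_b$, and an element of $I^{R'}\Omega\cap\Omega_N$. Since $2^a=2^CR$ and $N\leq2^{C+1}R'$, the last two terms lie in $I_e^c\Omega$ by Lemma \ref{lcount}.
\end{proof}

\section{Detection by formal modules}\label{sdet}
We now construct a diagram of formal group laws on which $x_{a,b}$ is nonzero, while the error term in Proposition \ref{pline} vanishes.

Fix a power of two $e\geq2C+3$, and write $g:=2e=2^\kappa$. Let $G$ be a cyclic group of order $g$, with generator $\gamma$. Let $\Pc$ be the category $0\rightrightarrows1$, and set $\Ic:=G\times\Pc$. Thus an $\Ic$-diagram is a pair of $G$-objects with two equivariant maps between them.

\supsect{\ref{sdet}.A}{A diagram of formal group laws}

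\begin{defn}\label{dlambda}
A \emph{diagram of formal group laws} consists of an $\Ic$-diagram $\Bb$ of commutative rings graded by weight, a homogeneous formal group law $F_i$ over each $\Bb(i)$, and a strict isomorphism $f_*F_i\cong F_j$ for each arrow $f:i\to j$, compatible with composition.

A string of arrows $i_0\to\dots\to i_s$ gives $s$ composable strict isomorphisms over $\Bb(i_s)$, and so a ring map $MU_*MU^{\otimes s}\to\Bb(i_s)$. These form a map of cosimplicial rings, which induces a multiplicative homomorphism
$$\lambda_{\Bb}:H^{s,N}(BP_*)\cong\Ext^{s,2N}_{MU_*MU}(MU_*,MU_*)\ \to\ H^s(\Ic;\Bb_N),$$
natural in $\Bb$. Here $H^s(\Ic;-)$ is the $s$-th derived functor of the limit. If the laws are $2$-typical, the map of cochains is defined on $\Omega$ itself, and can be reduced modulo any invariant ideal.

Over torsion-free rings strict isomorphisms are unique, so compatibility with composition is automatic.
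\end{defn}

\begin{defn}
Let $\zeta$ be a primitive $g$-th root of unity, $\Oc:=\Z_2[\zeta]$ and $\pi:=\zeta-1$, so that $(2)=(\pi^e)$ and $\Oc/\pi=\F$. Let $(V,VT)$ be the Hopf algebroid of $\Oc$-typical formal $\Oc$-modules (see \cite[\S 21]{Haz} or \cite[Appendix A2]{RavC}). Thus
$$V=\Oc[u_1,u_2,\dots]\qquad\text{and}\qquad VT=V[t_1,t_2,\dots],$$
where $u_i$ and $t_i$ have weight $2^i-1$. We use the Araki generators. The universal module $F$ has logarithm $\sum_i\ell_ix^{2^i}$, where $\ell_0=1$ and
\begin{equation}\label{eqlog}
(\pi-\pi^{2^n})\,\ell_n=\sum_{0\leq i<n}\ell_iu_{n-i}^{2^i},\qquad\eta_R(\ell_n)=\sum_{0\leq i\leq n}\ell_it_{n-i}^{2^i}.
\end{equation}
Modulo $\pi$ we have $[\pi](x)=\sum^F_{i\geq1}u_ix^{2^i}$. As for $BP$, it follows that modulo $\pi$
\begin{equation}\label{eqetar}
\begin{aligned}
\eta_R(u_1)&=u_1,\qquad\eta_R(u_2)=u_2+u_1t_1^2+u_1^2t_1,\\
\eta_R(u_{n+1})&\in u_1t_n^2+u_1^{2^n}t_n+(V/\pi)[t_1,\dots,t_{n-1}].
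\end{aligned}
\end{equation}

Let $\gamma$ act on $V$ and $VT$ by multiplication by $\zeta^m$ in weight $m$. The units $\eta_L$ and $\eta_R$ are equivariant, and
$$\psi_m(x):=\zeta^{-m}[\zeta^m](x)$$
is a strict isomorphism from $F$ to $\gamma^m_*F$. For $m=1,2,4,\dots,e$ let $\delta_m\in V$ be the coefficient of $x^{4^m}$ in $\psi_m$, and let $\delta$ be the product of these elements. We define $\Bb$ to be the diagram of formal group laws
$$\eta_L,\eta_R:\ B:=V[\delta^{-1}]\ \rightrightarrows\ B':=VT[\eta_L(\delta)^{-1},\eta_R(\delta)^{-1}],$$
with the law $F$ on both rings.
\end{defn}

\begin{lemma}\label{lmodule}
\begin{enumerate}
\item[(a)] The element $\delta$ is nonzero modulo $(\pi,u_1)$.
\item[(b)] The map $BP_*\to V$ classifying $F$ sends $I_e^{e\kappa}$ into $gV$.
\item[(c)] If $f$ is an element of weight $N$ in the fraction field of $V/\pi$, and $\eta_L(f)=\eta_R(f)$, then $f$ is $0$ or $u_1^N$.
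\end{enumerate}
\end{lemma}

\begin{proof}
(a) For $m=1,2,4,\dots,e$ the element $\zeta^m-1$ is a unit times $\pi^m$. Modulo $(\pi,u_1)$ the leading term of $[\pi](x)$ is $u_2x^4$. Therefore $\psi_m(x)\equiv x+_F[\zeta^m-1](x)$ begins with $x+u_2^{(4^m-1)/3}x^{4^m}$, and $\delta$ is congruent to a power of $u_2$.

(b) By \eqref{eqlog} we have $\ell_i\in\pi^{-i}V$. The Hazewinkel generators of $BP_*$ satisfy $v_n=2\ell_n-\sum_{0<i<n}\ell_iv_{n-i}^{2^i}$, so by induction $v_n$ maps into $\pi^{e-n}V$ for $n\leq e$. Thus $I_e$ maps into $\pi V$, and $(\pi^{e\kappa})=(g)$.

(c) By \eqref{eqetar} the elements $\eta_R(u_n)$, $n\geq2$, are algebraically independent over $V/\pi$. So $f$ is a rational function of $u_1$ alone.
\end{proof}

\supsect{\ref{sdet}.B}{The image of the bracket class}

\begin{prop}\label{pdetect}
If $a\geq e\kappa$ and $b\geq a+2$, the image of $\lambda_{\Bb}(x_{a,b})$ in $H^3(\Ic;\Bb_N/g)$ is nonzero.
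\end{prop}

\begin{proof}
Write $d:=\eta_R-\eta_L$. In weights divisible by $g$ the group $G$ acts trivially. So in these weights $H^*(\Ic;\Bb)$ is computed by the tensor product of the complexes
$$\Z\xrightarrow{\ 0\ }\Z\xrightarrow{\ g\ }\Z\xrightarrow{\ 0\ }\Z\xrightarrow{\ g\ }\cdots\qquad\text{and}\qquad B\xrightarrow{\ d\ }B'.$$
Since $B$ is torsion-free, we get
\begin{equation}\label{eqhthree}
H^3(\Ic;\Bb_N)=B'_N/(gB'_N+dB_N).
\end{equation}
This group is killed by $g$, so it injects into $H^3(\Ic;\Bb_N/g)$. It therefore suffices to show that $\lambda_{\Bb}(x_{a,b})\neq0$.

\smallskip
\emph{Step 1.} We first identify this class. In weights divisible by $g$ we have an isomorphism of rings $H^*(\Ic;\Bb/2)\cong H^*(G;\F)\otimes H^*(\Pc;\Bb/2)$. Let $\chi$ generate $H^1(G;\F)$, and write $[y]$ for the class in $H^1(\Pc;\Bb/2)$ of an element $y\in B'$.

The coefficient of $x^2$ in $\psi_1$ is $(1-\zeta)\ell_1$, which is congruent to $u_1$ mod $\pi$. Its $2^a$-th power is thus congruent to $u_1^{2^a}$ mod $2$. So the mod $2$ cocycle $T_a$ maps to $\chi\,u_1^{2^a}+[t_1^{2^a}]$, and similarly for $T_b$. Since $\chi^2=0$ and $H^2(\Pc;-)=0$, the product $T_aT_b$ maps to $\chi\,[\omega]$, where
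$$\omega:=u_1^{2^a}t_1^{2^b}+u_1^{2^b}t_1^{2^a}.$$
The evident integral lift of $\chi\,[\omega]$ has coboundary $g\omega$. Hence its Bockstein, which is $\lambda_{\Bb}(x_{a,b})$, is the class of $e\omega$ in \eqref{eqhthree}.

\smallskip
\emph{Step 2.} Suppose that this class vanishes, so that $e\omega\equiv df$ mod $g$ for some $f\in B_N$. In particular $df\equiv0$ mod $e$.

Since $\eta_R(u_1)\equiv u_1$ mod $\pi$ and $2^{e\kappa}$ divides $N$, we have $d(u_1^N)\equiv0$ mod $g$. By Lemma \ref{lmodule}(c), $f=\epsilon u_1^N+\pi f_1$ with $\epsilon\in\{0,1\}$, and then $df_1\equiv0$ mod $e/\pi$. Repeating this argument gives $f=\alpha u_1^N+ef'$, with $\alpha\in\Oc$ and $f'\in B_N$. Thus $e\omega\equiv e\,df'$ mod $g$, and so $\omega\equiv df'$ mod $2$.

\smallskip
\emph{Step 3.} Now work modulo $\pi$. By \eqref{eqetar} we have $d(u_2/u_1)=t_1^2+u_1t_1$. Hence the rational function
$$\beta:=\sum_{i=a}^{b-1}u_1^{N-2^{i+1}}\Big(\frac{u_2}{u_1}\Big)^{2^i}$$
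satisfies
$$d\beta=\sum_{i=a}^{b-1}\big(u_1^{N-2^{i+1}}t_1^{2^{i+1}}+u_1^{N-2^i}t_1^{2^i}\big)=\omega.$$
By Lemma \ref{lmodule}(c), $\beta-f'$ is $0$ or $u_1^N$. By Lemma \ref{lmodule}(a), $f'$ has no pole along $u_1=0$, so neither has $\beta$. But the last term of $\beta$ is $u_1^{2^a-2^{b-1}}u_2^{2^{b-1}}$, and $2^a<2^{b-1}$. This is a contradiction.
\end{proof}

Combining this with the previous section, we obtain:

\begin{thm}\label{tdetect}
There is an integer $a_1$ such that for $a\geq a_1$ and $b\geq a+2$, every class $x\in H^{3,N}(BP_*)$ whose image under the Thom map is $z_{a,b}$ satisfies $\lambda_{\Bb}(x)\neq0$.
\end{thm}

\begin{proof}
Since $\Sq^0$ is injective on the $3$-line, $x$ reduces mod $I$ to $z_{a-1,b-1}$. Apply Proposition \ref{pline} with $c=e\kappa$. By Lemma \ref{lmodule}(b), $\lambda_{\Bb}(x)$ and $\lambda_{\Bb}(x_{a,b})$ then have the same image in $H^3(\Ic;\Bb_N/g)$, and this is nonzero by Proposition \ref{pdetect}. The conditions imposed on $a$ do not involve $b$.
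\end{proof}

\section{Passage from formal modules to spectra}\label{stop}
In this section we construct a diagram of ring spectra whose homotopy maps to $\Bb$, and show that it kills all permanent cycles in the relevant degrees. We then deduce the main results.

\supsect{\ref{stop}.A}{A diagram of spectra with a gap}

\begin{mysubsection}{Norms of Real bordism}\label{shhr}
We recall what we need from \cite{HHR}. For a nontrivial subgroup $H\subseteq G$, let $\rho_H$ and $\sigma_H$ be its real regular and sign representations.

The $G$-commutative ring spectrum $\MUG=N_{C_2}^GMU_{\mathbb R}$ has underlying spectrum $MU^{\wedge e}$. Its underlying homotopy ring carries a formal group law $F^u$, and classifies chains of strict isomorphisms $F^u\to\gamma_*F^u\to\dots\to\gamma_*^{e-1}F^u$. The element $\gamma^e$ acts by $(-1)^j$ in weight $j$. For $H$ of index $m$ there are classes $\bar r_i^H\in\pi^{C_2}_{i\rho_{C_2}}\MUG$, whose underlying classes are the coefficients of $x^{i+1}$ in the strict isomorphism from $F^u$ to the $2$-typification of $\gamma^m_*F^u$ (see \cite[\S 5.4]{HHR}).

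Let $D\in\pi^G_{l\rho_G}\MUG$ be a class whose restriction to each nontrivial $H$ is divisible by $N_{C_2}^H\bar r^H_{2^k-1}$, for some $k=k(H)\geq1$. Put $R:=D^{-1}\MUG$. Then:
\begin{enumerate}
\item[(a)] (Slice and Gap Theorems, \cite[\S\S 6, 8]{HHR}) For every nontrivial cyclic $2$-group $G$, the spectrum $\MUG$ is pure and isotropic. This property is preserved by restriction to nontrivial subgroups and by $\Sigma^{j\rho_G}$ for all $j\in\Z$. If $X$ is pure and isotropic, then $\pi_i^GX=0$ for $-4<i<0$.
\item[(b)] (Slice differentials, \cite[\S 9]{HHR}) For each nontrivial $H$ the class $u_{2\sigma_H}^{2^k}$ is a permanent cycle for $R$. That is, some element of $\pi^H_{2^{k+1}(1-\sigma_H)}R$ has a unit as its underlying class.
\item[(c)] (Homotopy Fixed Point Theorem, \cite[\S 10]{HHR}) For every $R$-module $X$, the map $X^G\to X^{hG}$ is an equivalence.
\end{enumerate}
\end{mysubsection}

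\begin{defn}
From now on we take
$$D:=N_{C_2}^G\Big(\prod_{1\neq H\subseteq G}\bar r^H_{4^{[G:H]}-1}\Big).$$
By the double coset formula it satisfies the condition of \S \ref{shhr}, with $k(H)=2[G:H]$. Let $\Rb$ be the $\Ic$-diagram of spectra underlying the two unit maps $R\rightrightarrows R\wedge R$. Its terms are complex oriented ring spectra with torsion-free homotopy in even degrees, so $\pi_{2*}\Rb$ is a diagram of formal group laws.
\end{defn}

\begin{lemma}\label{lmap}
There is a map of diagrams of formal group laws $\pi_{2*}\Rb\to\Bb$.
\end{lemma}

\begin{proof}
The chain $F\to\gamma_*F\to\dots\to\gamma_*^{e-1}F$ is classified by a ring map $\pi_{2*}MU^{\wedge e}\to V$. Rationally the source is generated by the coefficients of the logarithms of the laws $\gamma^j_*F^u$. Since $\zeta^e=-1$, it follows that the map is equivariant.

As $F$ is $2$-typical, the underlying class of $\bar r^H_{4^m-1}$ is sent to $\delta_m$, where $m=[G:H]$. The underlying class of $D$ is a product of conjugates of these classes, so it is sent to a root of unity times $\delta^e$. We thus obtain an equivariant map $\pi_{2*}R\to B$.

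A ring map out of $\pi_{2*}(R\wedge R)$ consists of two ring maps out of $\pi_{2*}R$, together with a strict isomorphism between the two images of $F^u$. The composites with $\eta_L$ and $\eta_R$, and the universal isomorphism over $VT$, therefore define $\pi_{2*}(R\wedge R)\to B'$. This is equivariant, because the source is rationally generated by the two copies of $\pi_{2*}R$.
\end{proof}

\begin{lemma}\label{lgap}
There is a power of two $M\geq8$ such that $\pi_{n-3}\holim_{\Ic}\Rb=0$ whenever $M$ divides $n$.
\end{lemma}

\begin{proof}
We first produce a periodicity class, as in \cite[\S 9]{HHR}. Since $D$ is a norm from $C_2$, the norms of its restrictions become invertible in $R$, so the norm maps are defined on the homotopy of $R$. If $H'\subset H$ has index $2$, then
$$|H|-\rho_H=\Ind_{H'}^H(|H'|-\rho_{H'})+|H'|\,(1-\sigma_H)$$
in $RO(H)$. Norms and products preserve the property of having a unit as underlying class. Using \S \ref{shhr}(b) and induction on $H$, we obtain a class $U\in\pi^G_{M'(g-\rho_G)}R$ with this property, where $M'$ is a power of $2$. Set $M:=M'g$.

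Let $X$ be $R$ or $R\wedge R$, and let $M$ divide $n$. Multiplication by a power of $U$ gives a $G$-map $\Sigma^{n-(n/g)\rho_G}X\to X$ which is an underlying equivalence. By \S \ref{shhr}(c) it follows that
$$\pi_{n+i}X^{hG}\ \cong\ \pi_i^G\,\Sigma^{-(n/g)\rho_G}X.$$
The spectrum on the right is a sequential colimit of suspensions, by multiples of $\rho_G$, of $\MUG$ or of $\MUG\wedge\MUG$. The latter is the restriction to $G$ of $MU^{((C_{2g}))}$, so both are pure and isotropic. By \S \ref{shhr}(a), $\pi_{n+i}X^{hG}=0$ for $-4<i<0$.

The result now follows from the exact sequence
$$\pi_{n-2}(R\wedge R)^{hG}\ \to\ \pi_{n-3}\holim_{\Ic}\Rb\ \to\ \pi_{n-3}R^{hG}.\qedhere$$
\end{proof}

\begin{prop}\label{pkill}
If $M$ divides $n=2N$, and $x\in H^{3,N}(BP_*)$ is a permanent cycle in the Adams--Novikov spectral sequence, then $\lambda_{\Bb}(x)=0$.
\end{prop}

\begin{proof}
By Lemma \ref{lmap} it suffices to show that $\lambda_{\pi_{2*}\Rb}(x)=0$.

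Since $\Rb$ has even homotopy, we have
$$\pi_{n-2}\holim_{\Ic}\tau_{\leq n-1}\Rb=H^0(\Ic;\pi_{n-2}\Rb).$$
This group is zero, because $\gamma^e$ acts on the torsion-free group $\pi_{n-2}R$ by $(-1)^{N-1}=-1$. By Lemma \ref{lgap} we conclude that
\begin{equation}\label{eqvanish}
\pi_{n-3}\holim_{\Ic}\tau_{\geq n}\Rb=0.
\end{equation}

Write $MU^\bullet$ for the cosimplicial spectrum $MU^{\wedge(\bullet+1)}$. The unit maps induce
\begin{equation}\label{eqzigzag}
\Tot\tau_{\geq n}MU^\bullet\ \to\ \holim_{\Ic}\Tot\tau_{\geq n}(\Rb\wedge MU^\bullet)\ \xleftarrow{\ \simeq\ }\ \holim_{\Ic}\tau_{\geq n}\Rb.
\end{equation}
The second map is an equivalence since the terms of $\Rb$ are complex oriented, so that $\pi_*(\Rb\wedge MU^\bullet)$ is a resolution of $\pi_*\Rb$.

There is a similar zigzag with $\tau_{\geq n}$ replaced by the $n$-th Postnikov layer. On $\pi_{n-3}$ it gives a homomorphism $H^{3,N}(BP_*)\to H^3(\Ic;\pi_n\Rb)$, and this is $\lambda_{\pi_{2*}\Rb}$ (compare \cite[\S 11]{HHR}). Indeed, consider the diagonal of the bicosimplicial ring of $\Ic$-cochains with values in $\pi_*(\Rb\wedge MU^\bullet)$. It receives two maps from $\pi_*MU^\bullet$: one through the factors $MU$, and one through the map of Definition \ref{dlambda}. The strict isomorphisms between the formal group law of $\Rb$ and those of the factors $MU$ define a cosimplicial homotopy between the two.

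From $E_2$ on, the Adams--Novikov spectral sequence is the spectral sequence of the tower $\Tot\tau_{\geq*}MU^\bullet$ (see \cite[\S 6]{Lev}). So the permanent cycle $x$ lifts to $\pi_{n-3}\Tot\tau_{\geq n}MU^\bullet$. By \eqref{eqvanish} this lift maps to zero under \eqref{eqzigzag}, and hence $\lambda_{\pi_{2*}\Rb}(x)=0$.
\end{proof}

\supsect{\ref{stop}.B}{The Adams $3$-line}

\begin{thm}\label{tbracket}
There is an integer $a_0$ such that for all $a\geq a_0$ and $b\geq a+2$, the class $z_{a,b}=h_a^2h_{b+1}+h_{a+1}h_b^2$ supports a nonzero differential in the Adams spectral sequence.
\end{thm}

\begin{proof}
Choose $a_0\geq a_1$ such that $M$ divides $2^{a_0}$, and put $n:=2N=2^{a+1}+2^{b+1}$. Suppose that $z_{a,b}$ is a permanent cycle. It is not a boundary, since $\Ext_A^{s,n-3+s+1}=0$ for $s\leq1$. So it detects an element $\alpha\in\pi_{n-3}S^0$ of Adams filtration exactly $3$.

The Adams--Novikov filtration of $\alpha$ is then at most $3$, and it is odd by sparseness. It is not $1$, since no nonzero class on the Adams--Novikov $1$-line survives in a stem congruent to $5$ mod $8$ (see \cite[\S 5.3]{RavC}). Hence $\alpha$ is detected by a permanent cycle $x\in H^{3,N}(BP_*)$. By naturality of the Thom map, the image of $x$ in $\Ext_A^{3,n}$ is $z_{a,b}$.

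Now $\lambda_{\Bb}(x)\neq0$ by Theorem \ref{tdetect}, while $\lambda_{\Bb}(x)=0$ by Proposition \ref{pkill}. This is a contradiction.
\end{proof}

We can now prove the New Doomsday Conjecture for $s=3$:

\begin{thm}\label{tmain}
There is an integer $n_0$ such that if $n$ is divisible by $2^{n_0}$, then no nonzero class in $\Ext_A^{3,n}(\F,\F)$ is a permanent cycle. In particular, no nonzero class in the image of $(\Sq^0)^{n_0}$ on the $3$-line survives.
\end{thm}

\begin{proof}
Let $n$ be divisible by a large power of $2$, and let $w\in\Ext_A^{3,n}$ be nonzero. By Proposition \ref{pproduct} with $d=1$ and $r=0$, multiplication by $h_0$ is injective on $\Ext_A^{4,n}$. Comparing the binary expansions of the degrees in \S \ref{nota}(a), we see that $w$ is one of the following, with all indices large.
\begin{enumerate}
\item $w=c_i$. Then $d_2(w)=h_0f_{i-1}$ (see \cite[Chapter VI]{BMMS}).
\item $w=h_ih_jh_l$, with $j\geq i+2$ and $l\geq j+2$. Then by \cite{Ad} and the Leibniz rule, $d_2(w)=h_0(h_{i-1}^2h_jh_l+h_ih_{j-1}^2h_l+h_ih_jh_{l-1}^2)$.
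\item $w=h_a^2h_{b+1}$ or $w=h_{a+1}h_b^2$, with $b\geq a+4$. Then $d_2(w)=h_0h_a^2h_b^2$.
\item $w=h_j^3$.
\item $w=z_{a,b}$, with $b\geq a+2$.
\end{enumerate}
In the first three cases $d_2(w)\neq0$ by \S \ref{nota}(b). In the fourth, $d_4(w)\neq0$ by the main theorem of \cite{BX}. The fifth case is Theorem \ref{tbracket}.
\end{proof}

\begin{remark}
We have not tried to optimize $a_0$ or $n_0$. As in \cite{HHR}, the argument does not identify the target of the differential on $z_{a,b}$. Lemma \ref{lgap} uses the gap down to its lower end $\pi_{-3}$, so the proof does not extend as it stands to the $4$-line.
\end{remark}

\begin{thebibliography}{BMMS}

\bibitem[Ad]{Ad} J.F.~Adams, \emph{On the non-existence of elements of Hopf invariant one}, Ann.\ of Math.\ \textbf{72} (1960), 20--104.

\bibitem[BHSZ]{BHSZ} A.~Beaudry, M.A.~Hill, X.D.~Shi and M.~Zeng, \emph{Models of Lubin--Tate spectra via Real bordism theory}, Adv.\ Math.\ \textbf{392} (2021), 108020.

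\bibitem[Br]{Bru} R.R.~Bruner, \emph{An infinite family in $\pi_*S^0$ derived from Mahowald's $\eta_j$ family}, Proc.\ Amer.\ Math.\ Soc.\ \textbf{82} (1981), 637--639.

\bibitem[BMMS]{BMMS} R.R.~Bruner, J.P.~May, J.E.~McClure and M.~Steinberger, \emph{$H_\infty$ ring spectra and their applications}, Lecture Notes in Math.\ \textbf{1176}, Springer, 1986.

\bibitem[BX]{BX} R.~Burklund and Z.~Xu, \emph{The Adams differentials on the classes $h_j^3$}, Invent.\ Math.\ \textbf{239} (2025); arXiv:2302.11869.

\bibitem[CF]{CF} J.D.~Christensen and M.~Frankland, \emph{Higher Toda brackets and the Adams spectral sequence in triangulated categories}, Algebr.\ Geom.\ Topol.\ \textbf{17} (2017), 2687--2735.

\bibitem[CPSK]{CPSK} E.~Cline, B.~Parshall, L.~Scott and W.~van der Kallen, \emph{Rational and generic cohomology}, Invent.\ Math.\ \textbf{39} (1977), 143--163.

\bibitem[Co]{Cohen} J.M.~Cohen, \emph{The decomposition of stable homotopy}, Ann.\ of Math.\ \textbf{87} (1968), 305--320.

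\bibitem[Ha]{Haz} M.~Hazewinkel, \emph{Formal groups and applications}, Academic Press, 1978.

\bibitem[HHR]{HHR} M.A.~Hill, M.J.~Hopkins and D.C.~Ravenel, \emph{On the nonexistence of elements of Kervaire invariant one}, Ann.\ of Math.\ \textbf{184} (2016), 1--262.

\bibitem[Hu]{Hung} N.H.V.~Hung, Section 2 of \emph{Algebraic Topology (Hanoi, August 2004): The problem session}, arXiv:0903.5034.

\bibitem[Kh]{Kh} A.~Kharouf, \emph{Higher order Toda brackets}, arXiv preprint, October 2020.

\bibitem[Le]{Lev} M.~Levine, \emph{The Adams--Novikov spectral sequence and Voevodsky's slice tower}, Geom.\ Topol.\ \textbf{19} (2015), 2691--2740.

\bibitem[Li]{Lin} W.-H.~Lin, \emph{$\Ext_A^{4,*}(\Z/2,\Z/2)$ and $\Ext_A^{5,*}(\Z/2,\Z/2)$}, Topology Appl.\ \textbf{155} (2008), 459--496.

\bibitem[LWX]{LWX} W.~Lin, G.~Wang and Z.~Xu, \emph{On the last Kervaire invariant problem}, arXiv:2412.10879.

\bibitem[Ma]{Mah} M.~Mahowald, \emph{A new infinite family in ${}_2\pi_*^s$}, Topology \textbf{16} (1977), 249--256.

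\bibitem[MRW]{MRW} H.R.~Miller, D.C.~Ravenel and W.S.~Wilson, \emph{Periodic phenomena in the Adams--Novikov spectral sequence}, Ann.\ of Math.\ \textbf{106} (1977), 469--516.

\bibitem[Mi1]{Min1} N.~Minami, \emph{The Adams spectral sequence and the triple transfer}, Amer.\ J.\ Math.\ \textbf{117} (1995), 965--985.

\bibitem[Mi2]{Min2} N.~Minami, \emph{The iterated transfer analogue of the new doomsday conjecture}, Trans.\ Amer.\ Math.\ Soc.\ \textbf{351} (1999), 2325--2351.

\bibitem[Mo]{Moss} R.M.F.~Moss, \emph{Secondary compositions and the Adams spectral sequence}, Math.\ Z.\ \textbf{115} (1970), 283--310.

\bibitem[Pa]{Pal} J.H.~Palmieri, \emph{The Lambda algebra and $\Sq^0$}, arXiv:0903.4975.

\bibitem[R1]{RavA} D.C.~Ravenel, \emph{The non-existence of odd primary Arf invariant elements in stable homotopy}, Math.\ Proc.\ Cambridge Philos.\ Soc.\ \textbf{83} (1978), 429--443.

\bibitem[R2]{RavC} D.C.~Ravenel, \emph{Complex cobordism and stable homotopy groups of spheres}, 2nd ed., AMS Chelsea, 2004.

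\bibitem[To]{Toda} H.~Toda, \emph{Composition methods in homotopy groups of spheres}, Ann.\ of Math.\ Studies \textbf{49}, Princeton Univ.\ Press, 1962.

\bibitem[Wa]{Wang} J.S.P.~Wang, \emph{On the cohomology of the mod-$2$ Steenrod algebra and the non-existence of elements of Hopf invariant one}, Illinois J.\ Math.\ \textbf{11} (1967), 480--490.

\end{thebibliography}

\end{document}
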